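\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Bs}{\operatorname{Bs}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Boundedness by the second Chern class]{Boundedness of Calabi--Yau manifolds by the second Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

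\begin{abstract}
Let $X$ be an irreducible simply connected Calabi--Yau $n$-fold with an ample divisor $H$. We prove that $c_2(X)\cdot H^{n-2}\geq \eta\,(H^n)^{(n-2)/n}$ with a uniform $\eta>0$, unless $X$ carries a non-trivial pseudo-effective divisor of very small degree. In Picard number one, such manifolds are therefore bounded by $c_2(X)\cdot H^{n-2}$ alone, with no hypothesis on the volume. Threefolds of Picard number one are also bounded by the degree of any single curve of positive arithmetic genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\bC$. A \emph{Calabi--Yau manifold} is a simply connected projective manifold of dimension $n\geq3$ with trivial canonical bundle which is not a product. Irreducible symplectic manifolds are allowed.

Good minimal models are built from canonically polarized bases and $K$-trivial fibers. The bases are bounded by their volume. For the fibers one chooses a polarization and applies the following theorem.

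\begin{thm}[\cite{KM}; see \cite{Bi1} for klt pairs]\label{thm:KM}
For fixed $n$ and $u$, the Calabi--Yau $n$-folds $X$ with an ample divisor $H$ such that $H^n\leq u$ form a bounded family.
\end{thm}

Birkar \cite{Bi2}, Jiang \cite{Ji} and Zhu \cite{Zh} proved relative versions of this result. Each of them assumes a bound for the volume of the polarization on the general fiber. Yau's finiteness conjecture predicts that, at least for threefolds, a polarization of bounded volume always exists. So one would like to know which geometric quantities control the volume.

The first candidate is the second Chern class, because of the next theorem.

\begin{thm}[\cite{Ya}]\label{thm:Yau}
If $H$ is an ample divisor on a Calabi--Yau $n$-fold $X$, then $c_2(X)\cdot H^{n-2}>0$.
\end{thm}

Inequalities among Chern classes and the cubic form of a threefold were found by Kanazawa and Wilson \cite{KW}, and Wilson \cite{Wi} studied boundedness when both $c_2$ and the cubic form are fixed. To our knowledge it was not known, even for threefolds of Picard number one, whether $c_2(X)\cdot H$ bounds $H^3$. Our main result is a uniform version of Theorem \ref{thm:Yau} which answers this in every dimension.

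\begin{thm}\label{thm:main}
Let $n\geq 3$ and $\iota>0$. There is $\eta>0$, depending only on $(n,\iota)$, with the following property. Assume that
\begin{itemize}
\item $X$ is a Calabi--Yau $n$-fold and $H$ is an ample divisor on $X$, and
\item $D\cdot H^{n-1}\geq\iota\,(H^n)^{(n-1)/n}$ for every pseudo-effective Cartier divisor $D\not\sim0$.
\end{itemize}
Then
\[
c_2(X)\cdot H^{n-2}\geq\eta\,(H^n)^{(n-2)/n}.
\]
\end{thm}

\begin{cor}\label{cor:bdd}
Let $n\geq3$ and $v>0$. Consider Calabi--Yau $n$-folds $X$ and ample divisors $H$ such that
\begin{itemize}
\item every pseudo-effective Cartier divisor $D\not\sim0$ on $X$ is big (for instance, $X$ has Picard number one), and
\item $c_2(X)\cdot H^{n-2}\leq v$.
\end{itemize}
Then $H^n\leq C(n)\,v^{n/(n-2)}$, and these $X$ form a bounded family.
\end{cor}

The same method bounds the volume in terms of a single subvariety.

\begin{thm}\label{thm:sub}
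For $n\geq3$ there is $\eta>0$ with the following property. Let $X$ be a Calabi--Yau $n$-fold of Picard number one and $H$ an ample divisor. Let $Z\subset X$ be a closed subscheme of codimension two such that $H^{n-2}(\cO_X)\to H^{n-2}(\cO_Z)$ is not surjective. Then
\[
Z\cdot H^{n-2}\geq\eta\,(H^n)^{(n-2)/n}.
\]
In particular, if $n=3$, every integral curve of degree less than $\eta\,(H^3)^{1/3}$ is smooth and rational.
\end{thm}

\begin{cor}\label{cor:three}
For a set of Calabi--Yau threefolds of Picard number one, each polarized by its ample generator $H$, the following are equivalent:
\begin{enumerate}
\item the set is bounded;
\item the numbers $c_2(X)\cdot H$ are bounded;
\item every member contains an integral curve of positive arithmetic genus, and the degrees of these curves are bounded.
\end{enumerate}
\end{cor}

\begin{rem}
We do not prove Yau's conjecture. Corollary \ref{cor:three} only reduces its Picard number one case to (2) or (3).

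The exponent $(n-2)/n$ is optimal, as one sees by scaling $H$. Some hypothesis on divisors is needed in Theorem \ref{thm:main}: a Calabi--Yau resolution of a quotient of an abelian threefold with isolated fixed points has a nef and big class orthogonal to $c_2$.

When the general fiber $F$ of a polarized fibration is as in Corollary \ref{cor:bdd}, the bound on $\vol(A|_F)$ in \cite{Ji,Zh} can be replaced by a bound on $c_2(F)\cdot (A|_F)^{\dim F-2}$.
\end{rem}

\noindent\textbf{Description of the proof.}
Let $(X,H)$ satisfy the assumptions of Theorem \ref{thm:main}, and put $\lambda=(H^n)^{1/n}$. Let $E$ be an $H$-semistable reflexive sheaf with trivial determinant and rank $r$, where $2\leq r\leq n$. Write $S^jE$ for its reflexive symmetric power, and set
\[
\delta(E)=\frac{c_2(E)\cdot H^{n-2}}{\lambda^{n-2}},\qquad
h_E(j,m)=\frac{n!\,h^0(X,S^jE(mH))}{(\rk S^jE)\,(m\lambda)^n}.
\]
For $T\geq1$ we call $E$ \emph{$T$-large} if $h_E(j,m)\geq\frac12$ for all sufficiently large $j,m$ with $T\lambda/8\leq j/m\leq4T\lambda$. Thus, in this range, $S^jE$ has about half as many twisted sections as a trivial bundle, or more.

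\begin{lthm}\label{A}
For every $T\geq1$ there is $\eta>0$, depending only on $(n,\iota,T)$, such that $\delta(E)\leq\eta$ implies that $E$ is $T$-large in each of the following cases:
\begin{enumerate}
\item $E=\Omega_X$;
\item $H$ generates $\operatorname{Pic}X$ and $\lambda\geq\lambda_0$, where $\lambda_0$ depends only on $n$.
\end{enumerate}
\end{lthm}

\begin{lthm}\label{B}
If $T$ is large in terms of $(n,\iota)$, then $\Omega_X$ is not $T$-large.
\end{lthm}

\begin{lthm}\label{C}
If $T$ is large in terms of $(n,\iota)$, and $E$ is a non-split extension of $\cO$ by $\cO$ outside a closed set of codimension at least two, then $E$ is not $T$-large.
\end{lthm}

Theorems \ref{A} and \ref{B} give Theorem \ref{thm:main}. Theorems \ref{A} and \ref{C}, with the Serre construction, give Theorem \ref{thm:sub}. Theorem \ref{A} comes from a bound for the nef threshold of $E$ on a general surface section. For the other two, a $T$-large sheaf yields a linear system separating many jets on a projective bundle over $X\times X$. Its Wronskian then vanishes too much over the diagonal.

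Several ideas here are borrowed. That a gap between successive minima produces a fibration goes back to \cite{EKL,HK,Na}, and we use the formalism of Ambro and Ito \cite{AI}. The idea of playing jets on a product against the vanishing of a determinant along the diagonal comes from OpenAI's work on effective Iitaka fibrations \cite{OA}. We use Wronskians in place of Frobenius, and no result of that work is needed. A qualitative relative of Theorem \ref{B} is the theorem of H\"oring and Peternell \cite{HP} that $\Omega_X$ is not pseudo-effective.

\section{Preliminaries}

\textbf{Notations and conventions.}
\begin{enumerate}
\item The symbols $X,H,\iota,\lambda,E,r$ keep the meaning given above. We write $F(m)$ for $F(mH)$, and $x_+=\max\{x,0\}$.
\item We put $\deg D=D\cdot H^{n-1}/\lambda^n$. Then $\deg H=1$, and
\begin{equation}\label{eq:iota}
\deg D\geq\iota/\lambda\quad\text{for every pseudo-effective Cartier divisor }D\not\sim0.
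\end{equation}
If $H$ generates $\operatorname{Pic}X$, this holds for every $\iota\leq\lambda$, and in particular for $\iota=1$.
\item The letters $c,C$ denote positive constants which may change from line to line. They depend at most on $(n,\iota)$, and never on $T$. Terms $o(\cdot)$ and $O(\cdot)$, and the meaning of $k\gg0$, may depend on all the data.
\item For $\pi:\bP(\cE)\to B$, the tautological class $\xi$ satisfies $\pi_*\cO(j\xi)=S^j\cE$. Thus $\bP(\Omega_B)$ parametrizes tangent lines.
\item An open set is \emph{big} if its complement has codimension at least two.
\end{enumerate}

\subsection{Holonomy and stability}\label{sec:hol}
We use the following standard facts.

By \cite{Ya,Be}, the complexified holonomy group $G$ of $X$ is $\mathrm{SL}_n$ or $\mathrm{Sp}_n$. Holomorphic tensors on $X$ and $X\times X$ are parallel. The bundle $T_X$ is stable, and $T_{X\times X}$ is the sum of two non-isomorphic stable bundles. The group $G$ is transitive on non-zero vectors. The stabilizer of a vector $v\neq0$ contains a maximal unipotent subgroup, whose fixed vectors are the multiples of $v$.

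Every torsion-free quotient of $\Omega_X^{\otimes m}$ has pseudo-effective determinant \cite{CP}. Hence, if $\cO_X(-D)$ embeds in $\Omega_X^{\otimes m}$, then $D$ is pseudo-effective.

For slopes with respect to a movable curve class, Harder--Narasimhan filtrations exist, and $\mu_{\max}$ is additive under reflexive tensor products \cite{GKP}.

\subsection{Successive minima}
Let $\Lambda$ be a big Cartier divisor on a smooth projective variety $P$ of dimension $d$. For $x\in P$, let $\Bs_t(x)$ be the common zero set of all $s\in H^0(k\Lambda)$, $k\geq1$, with $\mult_xs>tk$. The numbers
\[
\varepsilon_i=\varepsilon_i(\Lambda)=\inf\{t\geq0:\operatorname{codim}_x\Bs_t(x)<i\}
\]
do not depend on the very general point $x$. They satisfy $\varepsilon_1\geq\dots\geq\varepsilon_d>0$, and $\mult_xs\leq\varepsilon_1k$ for every non-zero $s\in H^0(k\Lambda)$.

\begin{thm}[\cite{AI}]\label{thm:AI}
$\varepsilon_1\cdots\varepsilon_d\leq\vol(\Lambda)\leq d!\,\varepsilon_1\cdots\varepsilon_d$.
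\end{thm}

Let $W_k(x)\subset\bigoplus_pS^p\Omega_{P,x}$ be the span of the initial forms at $x$ of the sections of $k\Lambda$. Its dimension is $h^0(k\Lambda)$. We recall the differentiation argument of \cite{EKL,Na,AI}.

\begin{lemma}\label{lem:diff}
Let $x$ be very general and let $t\geq0$ be rational.
\begin{enumerate}
\item $W_k(x)$ is closed under partial derivatives.
\item If $F\ni x$ is an irreducible component of $\Bs_t(x)$ and $s\in H^0(k\Lambda)$, then $\mult_Fs\geq\mult_xs-tk$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p=\mult_xs$. Near $x$, the sections of multiplicity at least $p$ at a variable point $x'$ form a vector bundle. Extend $s$ to a local section $s(x',y)$ of it. A derivative of $s(x',y)$ in $x'$ is again a section of $k\Lambda$. It has multiplicity at least $p-1$ at $x'$, and its term of degree $p-1$ is minus the corresponding derivative of the term of degree $p$. This gives (1).

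For (2), spread $F$ out to a family $\mathfrak F$ of components of $\Bs_t(x')$ through $x'$. All derivatives in $x'$ of order less than $p-tk$ vanish on $\mathfrak F$. The family dominates the $y$-factor, so the $x'$-directions generically span its normal space. Hence $s(x',y)$ has multiplicity at least $p-tk$ along $\mathfrak F$. Now restrict to $x'=x$.
\end{proof}

\subsection{Sections of semistable sheaves}
Fix $q$ such that $qH$ is very ample and both $E$ and $\Omega_X$ are semistable on a general complete intersection curve $\Gamma$ of members of $|qH|$. This is possible by the Mehta--Ramanathan theorem \cite{HL}. Every tensor construction in $E$ and $\Omega_X$ is then semistable of degree zero on $\Gamma$.

\begin{lemma}\label{lem:upper}
There is $b$, depending only on $n$ and $q$, with the following property. Let $F$ be a subsheaf of a reflexive tensor construction in $E$ and $\Omega_X$. Suppose that the Harder--Narasimhan factors of $F|_\Gamma$, for general $\Gamma$, have ranks $r_a$ and slopes $\mu_a\,(H\cdot\Gamma)$. Then $\mu_a\leq0$, and
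\[
h^0(X,F(m))\leq\frac{\lambda^n}{n!}\sum_ar_a(m+\mu_a+b)_+^n\leq\frac{\lambda^n}{n!}(\rk F)(m+b)_+^n.
\]
\end{lemma}
\begin{proof}
The sheaf $F$ is locally free near $\Gamma$. Filtering sections by their order along $\Gamma$ gives
\[
h^0(F(m))\leq\sum_{i\geq0}\binom{i+n-2}{n-2}h^0(\Gamma,F(m-iq)).
\]
A semistable bundle of rank $\rho$ and slope $\mu$ on a curve has at most $\rho(\mu+1)_+$ independent sections. Sum over $i$, using $H\cdot\Gamma=q^{n-1}\lambda^n$.
\end{proof}

The same proof works on a general complete intersection surface $\Sigma\supset\Gamma$. There it gives $h^0(\Sigma,F(m))\leq\frac12(H^2\cdot\Sigma)(\rk F)(m+b)_+^2$.

\subsection{Wronskians}
\begin{lemma}\label{lem:Wr}
Let $L$ be a line bundle on a smooth variety $P$ of dimension $d$, and let $V\subset H^0(L)$ be a finite-dimensional space separating $M$-jets at some point. Put $N=\binom{M+d}{d}$. Suppose that a subset $S\subset P$ is covered by subvarieties $Y_u$ such that
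\[
\operatorname{codim}_V\{s\in V:\mult_{Y_u}s\geq2M\}\leq N/2.
\]
Then $L^N\otimes\omega_P^{NM/(d+1)}$ has a non-zero section of multiplicity at least $NM/2$ at every point of $S$.
\end{lemma}
\begin{proof}
Choose $V'\subset V$ of dimension $N$ which still separates $M$-jets at that point. The determinant of $V'\otimes\cO_P\to J^M(L)$ is a non-zero section of the stated line bundle. For each $u$, choose a basis of $V'$ in which at least half of the elements vanish to order $2M$ along $Y_u$. The corresponding columns vanish to order at least $M$ along $Y_u$.
\end{proof}

\section{Boundedness}

\subsection{Boundedness of successive minima}
In this subsection we show that the successive minima are comparable unless there is a foliation of degree zero whose leaves carry few sections.

\begin{prop}\label{prop:round}
Let $P$ be a smooth projective variety of dimension $d\leq4n$, and measure degrees against a movable curve class. Let $\Lambda$ be a big Cartier divisor, and put $w=\vol(\Lambda)^{1/d}$. Assume that
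\begin{itemize}
\item $\deg\Omega_P=0$, and each subsheaf of $\Omega_P$ has degree $0$ or at most $-\iota/\lambda$, and
\item $\deg\Lambda\leq2$ and $w\geq\lambda$.
\end{itemize}
Then one of the following holds.
\begin{enumerate}
\item $\varepsilon_1(\Lambda)\leq Cw$, and for $k\gg0$ the system $|k\Lambda|$ separates $\lfloor cwk\rfloor$-jets at a very general point.
\item There is a foliation $\cF\subset T_P$ of degree zero and rank $s$, $0<s<d$, with algebraic leaves. The closure $F$ of a very general leaf satisfies
\begin{equation}\label{eq:leaf}
\dim\operatorname{Im}\bigl(H^0(P,k\Lambda)\to H^0(F,k\Lambda|_F)\bigr)\leq C(wk)^s
\end{equation}
for large and divisible $k$. The foliation is preserved by any group which acts on an open subset of $P$ and compatibly on the spaces $H^0(P,k\Lambda)$.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1.} In this step we place the initial forms in a box.

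Let $x$ be very general, and choose rational $t_1\geq\dots\geq t_d$ with $\varepsilon_i<t_i\leq2\varepsilon_i$. Let $\cT_i\subset T_xP$ be the linear span of the reduced tangent cone of $\Bs_{t_i}(x)$ at $x$. These spaces decrease with $i$, and $\dim\cT_i\geq d-i+1$.

By Lemma \ref{lem:diff}(2), a form of degree $p$ in $W_k(x)$ has multiplicity at least $p-t_ik$ at each vector $v$ of this cone. So its degree in the direction $v$ is at most $t_ik$. Its degree in any direction belonging to $\cT_i$ is then at most $\ell_i:=dt_ik$.

Choose a basis $v_i\in\cT_i$, with dual coordinates $z_i$, and any monomial order. The set $\mathcal M_k$ of leading exponents of $W_k(x)$ lies in the box $\prod[0,\ell_i]$. It has $h^0(k\Lambda)$ elements. By Theorem \ref{thm:AI}, for $k\gg0$ its density in the box is at least some $\kappa=\kappa(d)>0$. It follows that
\begin{equation}\label{eq:half}
\text{at least half of the }\alpha\in\mathcal M_k\text{ satisfy }\alpha_i\geq\frac{\kappa\ell_i}{4d}\text{ for all }i.
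\end{equation}
By Lemma \ref{lem:diff}(1), $\mathcal M_k$ is closed under decreasing coordinates. It therefore contains all exponents of total degree at most $c\,\varepsilon_dk$, and $|k\Lambda|$ separates jets of this order.

If $\varepsilon_1\leq Cw$, then $\varepsilon_d\geq cw$ by Theorem \ref{thm:AI}. So to obtain (1) it is enough to bound $\varepsilon_1/w$.

\textit{Step 2.} In this step we produce the foliation.

We use constants $8\leq K_1\leq\dots\leq K_{d-1}$, each taken large in terms of $d$ and its predecessors. If $\varepsilon_i\leq K_i\varepsilon_{i+1}$ for all $i$, then $\varepsilon_1\leq Cw$ and we are done. Otherwise let $e$ be the first index with $\varepsilon_e>K_e\varepsilon_{e+1}$. Put $s=d-e$ and $t=t_{e+1}$. Then
\[
t\leq\varepsilon_e/4,\qquad \varepsilon_1\leq K_1\cdots K_{e-1}\varepsilon_e .
\]

The set $\Bs_t(x)$ has a component $F\ni x$ of dimension $s$. It remains a component of $\Bs_{t'}(x)$ for $t\leq t'<\varepsilon_e$. A very general point $y\in F$ is very general in $P$, and Lemma \ref{lem:diff}(2) gives $\Bs_t(y)\subset\Bs_{2t}(x)$. Near $y$ the right side is $F$, and the left side has dimension $s$. Hence $\Bs_t(y)=F$ near $y$.

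Thus the spaces $\cT_{e+1}$ are the tangent spaces of a foliation $\cF$ of rank $s$, and $F$ is the closure of a leaf. Its invariance is clear from the construction.

\textit{Step 3.} We show that either $\deg\cF=0$ or $\varepsilon_1\leq Cw$.

Let $N^*\subset\Omega_P$ be the conormal sheaf of $\cF$, and write $\deg N^*=\deg\cF=-\beta\leq0$. Filter $\Omega_P$ by the Harder--Narasimhan filtration of $N^*$, followed by $\Omega_P$ itself. Call the quotients $Q_a$.

Keep $v_{e+1},\dots,v_d$, and choose the other basis vectors so that $z_1,\dots,z_e$ are adapted to this filtration. Step 1 still applies if we put $\ell_i=dt_1k$ for $i\leq e$. The density $\kappa$ now depends on $d,K_1,\dots,K_{e-1}$, but not on $K_e$.

Let $\mu_i$ be the maximal slope of the quotient to which $z_i$ belongs. Since subsheaves of $\Omega_P$ have non-positive degree,
\[
\mu_i\leq0\ \ (i\leq e),\qquad\sum_{i\leq e}\mu_i=-\beta,\qquad\mu_i\leq\beta\ \ (i>e).
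\]

Filter the trivial bundle $H^0(k\Lambda)\otimes\cO_P$ by the kernels of the maps to the jet bundles. The graded pieces embed in the sheaves $S^p\Omega_P(k\Lambda)$. Refine this filtration by the lexicographic filtration of $S^p\Omega_P$, whose quotients are, in codimension one, of the form $\bigotimes_aS^{p_a}Q_a$. For a compatible monomial order, the ranks of the resulting pieces count the elements of $\mathcal M_k$ of multidegree $(p_a)$. Adding degrees and using \S\ref{sec:hol}, we get
\[
0\leq\sum_{\alpha\in\mathcal M_k}\Bigl(k\deg\Lambda+\sum_i\alpha_i\mu_i\Bigr).
\]
By \eqref{eq:half}, the mean of $\alpha_i$ is at least $\kappa\varepsilon_1k/8$ for $i\leq e$. For $i>e$ it is at most $dtk$. Therefore
\[
\beta\,(\kappa\varepsilon_1/8-d^2t)\leq2.
\]
Take $K_e\geq32d^2/\kappa$. Then $\beta\kappa\varepsilon_1\leq32$. If $\beta\neq0$, then $\beta\geq\iota/\lambda$, so $\varepsilon_1\leq C\lambda\leq Cw$.

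\textit{Step 4.} It remains to prove \eqref{eq:leaf}.

For large and divisible $k$, the sections of $k\Lambda$ of multiplicity greater than $3\varepsilon_ek/4$ at $x$ have $F$ as a component of their common zero set. They vanish along $F$ to order at least $\varepsilon_ek/2$. Let $A_k$ be the free part of $|k\Lambda|$ on a resolution of its base ideal, and identify $F$ with its strict transform. The refined B\'ezout inequality \cite[Chapter 12]{Fu} gives
\[
(\varepsilon_ek/2)^e\,(A_k^s\cdot F)\leq A_k^d\leq(wk)^d.
\]
Since $\varepsilon_e\geq c\,\varepsilon_1\geq cw$, we obtain $A_k^s\cdot F\leq C(wk)^s$. The map defined by $A_k$ is generically finite on $F$, and a non-degenerate $s$-fold in $\bP^{h-1}$ has degree at least $h-s$. This proves \eqref{eq:leaf}.
\end{proof}

We will apply the proposition to $\bP(\cE)$, where $(B,\cE)$ is one of
\[
(X,\cO_X),\qquad(X,\Omega_X),\qquad(X\times X,\Omega_{X\times X}),
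\]
or where $B=X\times X$ and $\cE$ is an extension of $\cO$ by $\cO$ on a big open set $B^\circ$. Put $A=H$ or $A=H\boxtimes H$ accordingly. In the first three cases set $B^\circ=B$ and $P=\bP(\cE)$.

In the last case we compactify as follows. Embed $\cE$ as a subbundle of $\cO(mA)^{\oplus p}|_{B^\circ}$. Extend it to a subbundle $\cE'$ on a smooth modification of $B$ which is an isomorphism over $B^\circ$, and put $P=\bP(\cE')$. Sections of $S^j(\cO(mA)^{\oplus p})(kA)$ extend from $B^\circ$ to $B$. Hence
\[
H^0(P,j\xi+kA)=H^0(B^\circ,S^j\cE(kA)).
\]

\begin{lemma}\label{lem:deg}
In each case $P$ has a movable curve class for which $\xi$ and the boundary divisors have degree zero, and a divisor pulled back from a factor $X$ keeps its degree.

Let $\cS$ be a subsheaf of $\Omega_P$, $T_P$ or $\pi^*T_B$. Then either $\deg\cS\leq-\iota/\lambda$, or $\det\cS$ is a multiple of $\xi$ over $B^\circ$.
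\end{lemma}
\begin{proof}
Take a general complete intersection curve $\Gamma_B\subset B^\circ$ for a large multiple of $A$. The bundle $\cE|_{\Gamma_B}$ is semistable of degree zero, so $\xi$ is nef on $\bP(\cE|_{\Gamma_B})$. The class $\xi^{\rk\cE-1}\cdot\bP(\cE|_{\Gamma_B})$ is therefore non-negative on effective divisors, and so it is movable \cite{BDPP}. A positive multiple has the required degrees.

Over $B^\circ$, write $\det\cS=a\xi-\sum D_i$, where $D_i$ comes from the $i$-th factor. By \eqref{eq:iota}, it is enough to show that each $D_i$ is pseudo-effective. The relative tangent sequence and the Euler sequence reduce us to the case where $\cS$, up to a twist by $\xi$, lies in the pullback of $\Omega_B$, $T_B$, $\cE$ or $\cE^*$. Pushing forward its Pl\"ucker section embeds $\cO(-\sum D_i)$ in a tensor construction in $\Omega_B$ and $\cE$. Restrict to a general copy of the $i$-th factor. In the last case, use also the filtration of $\cE$ with trivial quotients. Since $T_X\cong\Omega_X^{n-1}$, we find that $\cO_X(-D_i)$ embeds in a tensor power of $\Omega_X$. Now apply \S\ref{sec:hol}.
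\end{proof}

Since $T_X$ is stable, alternative (2) cannot occur for $(P,\Lambda)=(X,H)$. We conclude:

\begin{cor}\label{cor:X}
$\varepsilon_1(H)\leq C\lambda$, and for $k\gg0$ the system $|kH|$ separates $\lfloor c\lambda k\rfloor$-jets at a very general point.
\end{cor}

\subsection{Boundedness of nef threshold}
In this subsection we prove Theorem \ref{A}. Here the constants $c,C$ depend only on $n$.

Let $\Sigma$ be a very general complete intersection surface of members of $|qH|$. The sheaf $E$ is locally free along $\Sigma$. Define
\[
\nu=\nu(E)=\min\{t:\ \xi+tH\text{ is nef on }\bP(E|_\Sigma)\}\geq0,\qquad\nu_0=\nu(\Omega_X).
\]
Since $E^*=\bigwedge^{r-1}E$ on $\Sigma$, we have $\nu(E^*)\leq(r-1)\nu$. Also $\delta(E)\geq0$ by the Bogomolov inequality.

In the next two lemmas $j\to\infty$. The error terms are uniform while $j/m$ stays in a compact subset of $(0,\infty)$.

\begin{lemma}\label{lem:lower}
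$\displaystyle h_E(j,m)\geq1-C\,\delta(E)\Bigl(\frac{j}{m\lambda}\Bigr)^2\Bigl(1+\frac{\nu j}{m}\Bigr)^{n-2}-o(1)$.
\end{lemma}
\begin{proof}
Put $F=S^jE$, and take a very general flag $X=X_n\supset\dots\supset X_2=\Sigma$ cut out by members of $|qH|$. Each $F|_{X_i}$ is reflexive \cite[\S1.1]{HL}. Hence
\[
\varphi_i(l):=h^0(X_i,F(l))-h^1(X_i,F(l))
\]
vanishes for $l\ll0$. The restriction sequence gives $\varphi_i(l)-\varphi_i(l-q)\geq\varphi_{i-1}(l)$. Therefore
\begin{equation}\label{eq:sum}
h^0(X,F(m))\geq\sum_{i\geq0}\binom{i+n-3}{n-3}\varphi_2(m-iq).
\end{equation}

Put $m_0=(j+r)(r-1)\nu$. If $l<-m_0$, then $(j+r)\xi-lH$ is ample on $\bP(E^*|_\Sigma)$. Kodaira vanishing and Serre duality give $H^1(\Sigma,F(l))=0$. Semistability gives $H^0(\Sigma,F(l))=0$. So $\varphi_2(l)=0$ for these $l$.

For $-m_0\leq l\leq m$ we use $\varphi_2=\chi-h^2$. We have
\[
\operatorname{ch}_2(F|_\Sigma)=-(\rk F)\,\frac{j(j+r)}{r(r+1)}\,c_2(E|_\Sigma),\qquad c_2(E|_\Sigma)=\frac{\delta(E)}{\lambda^2}\,(H^2\cdot\Sigma).
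\]
Bounding $h^2$ by Serre duality and Lemma \ref{lem:upper} on $\Sigma$, we get from Riemann--Roch
\[
\varphi_2(l)\geq(\rk F)(H^2\cdot\Sigma)\Bigl(\frac{l_+^2}{2}-\frac{\delta(E)j^2}{\lambda^2}-O(j)\Bigr).
\]
As $H^2\cdot\Sigma=q^{n-2}\lambda^n$, substitution in \eqref{eq:sum} gives
\[
\frac{h^0(X,F(m))}{(\rk F)\lambda^n}\geq\frac{m^n}{n!}-\frac{\delta(E)j^2}{\lambda^2}\cdot\frac{(m+m_0)^{n-2}}{(n-2)!}-O(j^{n-1}).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:loss}
Suppose that $\nu>0$, and put $\theta=\nu/(4n\max\{\nu,\nu_0\})$. If $m\leq\nu j/2$, then
\[
h_E(j,m)\leq1-c\,\theta^{2n}\min\Bigl\{1,\frac{\iota j}{m\lambda}\Bigr\}+o(1).
\]
\end{lemma}
\begin{proof}
\textit{Step 1.} We find a base locus lying over a divisor of $X$.

Let $P^\circ=\bP(E)$, taken over the locally free locus of $E$. For every very general $\Sigma$ there is a curve $R\subset\bP(E|_\Sigma)$ with $\xi\cdot R<-\frac34\nu\,H\cdot R$. Necessarily $H\cdot R>0$. We have $\Omega_{P^\circ/X}\subset\pi^*E(-\xi)$, so the bounds on the nef thresholds give, on the normalization of $R$,
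\[
\mu_{\max}(\Omega_{P^\circ}|_R)\leq n\max\{\nu,\nu_0\}\,H\cdot R.
\]
A section of $j\xi+mH$ on $P^\circ$ with multiplicity $p$ along $R$ has as leading term a non-zero section of $S^p\Omega_{P^\circ}(j\xi+mH)|_R$. Comparing slopes gives $p\geq\theta j$.

So all sections have multiplicity at least $p_0=\lceil\theta j\rceil$ along the closure of the union of the curves $R$. The image of this set meets every very general $\Sigma$ in dimension at least one. The set therefore contains an irreducible subvariety $S'$ which is generically finite over a prime divisor $S\subset X$.

\textit{Step 2.} We count the sections which are lost.

Let $F'\subset F=S^jE$ consist of the local sections of multiplicity at least $p_0$ along $S'$. Then $H^0(F'(m))=H^0(F(m))$ and $F(-p_0S)\subset F'$.

After an \'etale base change near a general point of $S$, one branch of $S'$ is a section over $S$. Since $p_0\leq j$, the sheaf $F$ surjects onto the jets of order less than $p_0$ along this branch, which has codimension $r$. So the length of $F/F'$ at the generic point of $S$ is at least
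\[
\binom{p_0+r-1}{r}\geq(1-o(1))\,\frac{\theta^rj}{r}\rk F.
\]
Thus the numbers $\mu_a$ attached to $F'$ in Lemma \ref{lem:upper} lie in $[-p_0\deg S,0]$. Their mean, weighted by rank, is at most $-(1-o(1))\theta^rj\deg S/r$. It follows that a proportion at least $\theta^{r-1}/(3r)$ of the rank has
\[
\mu_a\leq-\frac{\theta^rj\deg S}{2r}\leq-\frac{\theta^r\iota j}{2r\lambda}.
\]
Apply Lemma \ref{lem:upper} and the inequality $(m-y)_+^n\leq m^n(1-\min\{1,y/m\})$ for $y\geq0$.
\end{proof}

\begin{lemma}\label{lem:nu0}
If $H$ generates $\operatorname{Pic}X$ and $\lambda\geq\lambda_0(n)$, then $\lambda\nu_0\leq C$.
\end{lemma}
\begin{proof}
Let $W_j\subset S^j\Omega_X$ be the saturated subsheaf whose general fiber is the degree $j$ part of $W_k(x)$, formed for $\Lambda=H$. Then $\sum_j\rk W_j=h^0(kH)$. By Corollary \ref{cor:X} with $\iota=1$, there is $c_0=c_0(n)$ such that $W_j=S^j\Omega_X$ for $j\leq c_0\lambda k$ and $k\gg0$.

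Let $L$ be a positive integer. Filtering $H^0(X\times X,LkH\boxtimes kH)$ by the order along the diagonal gives
\[
h^0(LkH)\,h^0(kH)\leq\sum_jh^0\bigl(W_j((L+1)k)\bigr).
\]

Suppose that $\lambda\geq2(L+1)/c_0$ and $\lambda\nu_0\geq4(L+1)/c_0$. For $c_0\lambda k/2\leq j\leq c_0\lambda k$ and $m=(L+1)k$, Lemma \ref{lem:loss} with $\iota=\lambda$ gives $h_{\Omega_X}(j,m)\leq1-c$. These values of $j$ account for a proportion at least $c$ of $\sum\rk W_j$. For the other $j$ use Lemma \ref{lem:upper}. Letting $k\to\infty$, we obtain
\[
L^n\leq(1-c)(L+1)^n,
\]
with $c$ independent of $L$. This fails for some $L=L(n)$, which proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{A}}]
Put $x=\lambda\nu$, and suppose that $x\geq1$. Then $\theta\geq c$. This is clear in case (1), and follows from Lemma \ref{lem:nu0} in case (2). Take $m=\lfloor\nu j/2\rfloor$ in Lemmas \ref{lem:lower} and \ref{lem:loss}. We get
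\[
c\min\{1,\iota/x\}\leq C\delta(E)/x^2,
\]
so $\delta(E)\geq c\min\{1,\iota\}$.

For small $\eta$ we therefore have $\lambda\nu<1$. In the range $T\lambda/8\leq j/m\leq4T\lambda$, Lemma \ref{lem:lower} now gives
\[
h_E(j,m)\geq1-C\eta\,T^n-o(1).
\]
This is at least $1/2$ once $\eta$ is small enough and $j$ is large.
\end{proof}

\subsection{Boundedness of positivity of the cotangent bundle}
In this subsection we prove Theorem \ref{B}. We first study the subsheaves which can occur in Proposition \ref{prop:round}(2).

\begin{lemma}\label{lem:vertical}
Let $B$ be $X$ or $X\times X$, with complexified holonomy group $G_B$, and let $P=\bP(\Omega_B)$. Let $\cF\subset T_P$ be a non-zero saturated subsheaf of degree zero. Then $\cF^v:=\cF\cap T_{P/B}$ is non-zero, and its restriction to a general fiber is $G_B$-invariant.
\end{lemma}
\begin{proof}
Let $\cS$ be the saturation of the image of $\cF$ in $\pi^*T_B$. By Lemma \ref{lem:deg}, the sheaf $\cF^v$, this image, and $\cS$ all have degree zero, and their determinants are multiples of $\xi$. The Pl\"ucker sections of $\cS$, and of the preimage of $\cF^v$ in $\pi^*T_B(\xi)$, are therefore holomorphic tensors on $B$. They are parallel, so $\cF^v$ and $\cS$ are $G_B$-invariant on fibers.

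Suppose that $\cF^v=0$. The determinant of $\cF\to\cS$ is a non-zero symmetric differential on $B$. It is parallel, and $G_B$ has a dense orbit on tangent vectors, so it is a constant. Hence $\cF\cong\cS$.

Write a general tangent vector as $v=\sum v_i$, according to the factors of $B$. The fiber of $\cS$ at $[v]$ contains a non-zero vector fixed by a maximal unipotent subgroup stabilizing $v$. This vector has the form $\phi(v)=\sum a_iv_i$, say with $a_1\neq0$. By invariance and parallel transport, $\phi(v)\in\cS$ for all general $v$, with the same constants $a_i$. So the section $\phi$ of $\pi^*T_B(\xi)$ lifts to a section of $T_P(\xi)$.

Over a coordinate chart of $B$, this section is induced by a vector field
\[
\sum\phi(v)^l\frac{\partial}{\partial x^l}+\sum Q^l(x,v)\frac{\partial}{\partial v^l}
\]
on the total space of $T_B$, with $Q^l$ quadratic in $v$. The field is unique up to adding the Euler field times a function linear in $v$. The total space has a holomorphic volume form, induced by that of $B$. Requiring zero divergence removes the ambiguity, so the local fields glue.

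If $B=X\times X$, fix a zero tangent vector on the second factor and project to the first. After dividing by $a_1$, we obtain the geodesic spray of a holomorphic affine connection on $X$. Then $c_2(X)=0$ in $H^4(X,\bC)$ by \cite{At}, contrary to Theorem \ref{thm:Yau}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{B}}]
Assume that $\Omega_X$ is $T$-large. Put $\tau=\lceil T\lambda\rceil$, and define $a$ by
\[
a^{2n-1}=\tau^{n-1}\lambda^n.
\]
Then $\tau/a\geq T^{n/(2n-1)}$. We will reach a contradiction when this ratio is large.

\textit{Step 1.} In this step we treat $Y=\bP(\Omega_X)$ and $\Lambda_Y=\tau\xi+H$.

By $T$-largeness and Lemma \ref{lem:upper}, we have $ca\leq\vol(\Lambda_Y)^{1/(2n-1)}\leq Ca$. For large $T$, Proposition \ref{prop:round} applies by Lemma \ref{lem:deg}. Suppose that alternative (2) holds.

By Lemma \ref{lem:vertical}, $\cF^v$ induces a non-zero $G$-invariant foliation on a general fiber $\bP^{n-1}$. It is regular, since $G$ is transitive. It must be the whole tangent bundle: otherwise its normal bundle $N$ would be ample, while $c_1(N)^{n-1}=0$ by Bott's vanishing theorem.

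Thus $\cF$ is pulled back from a foliation of degree zero on $X$. By stability, its leaves are the fibers of $Y\to X$. By $T$-largeness and Lemma \ref{lem:upper}, the global sections of $S^{\tau k}\Omega_X(k)$ generate a subsheaf of rank at least $c(\tau k)^{n-1}$. Then \eqref{eq:leaf} gives $\tau\leq Ca$, which is false for large $T$.

Hence alternative (1) holds:
\begin{equation}\label{eq:Y}
\varepsilon_1(\Lambda_Y)\leq Ca,\quad\text{and }|k\Lambda_Y|\text{ separates }\lfloor cak\rfloor\text{-jets at a very general point.}
\end{equation}

Write $R_{b,k}=H^0(Y,b\xi+kH)$, and let $k$ be large and divisible. For $\tau k/4\leq b\leq3\tau k/4$, the space $R_{b-\tau k/8,\,7k/8}$ is non-zero by $T$-largeness. Multiplying it by $H^0(Y,(k/8)\Lambda_Y)$, we see that $R_{b,k}$ also separates $\lfloor cak\rfloor$-jets at a very general point.

\textit{Step 2.} In this step we treat $P=\bP(\Omega_{X\times X})$ and $\Lambda=\tau\xi+H\boxtimes H$.

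Here $d=4n-1$. The group $\bG_m$ acts by $[v_1,v_2]\mapsto[v_1,uv_2]$, and the open set $P^\times=\{v_1\neq0,\ v_2\neq0\}$ is a $\bG_m$-torsor over $Y\times Y$. The weight decomposition is
\begin{equation}\label{eq:weights}
H^0(P,j\xi+m\,H\boxtimes H)=\bigoplus_{b=0}^jR_{b,m}\otimes R_{j-b,m}.
\end{equation}
By Step 1 and Lemma \ref{lem:upper}, the number $w=\vol(\Lambda)^{1/d}$ satisfies
\[
c\,\tau a^{d-1}\leq w^d\leq C\tau a^{d-1}.
\]

Suppose that alternative (2) of Proposition \ref{prop:round} holds. By Lemma \ref{lem:vertical}, the fiber of $\cF^v$ at a general point $[v_1,v_2]$ contains a non-zero vector fixed by the product of two maximal unipotent subgroups stabilizing $v_1$ and $v_2$. Modulo $\bC(v_1,v_2)$, such a vector lies in $\bC v_1\oplus\bC v_2$. So $\cF$ contains the direction of the $\bG_m$-action.

Thus $F\cap P^\times$ is the preimage of an $(s-1)$-dimensional subvariety through a very general point of $Y\times Y$. Sections of different weights remain independent on $F$. By Step 1, each weight $b\in[\tau k/4,3\tau k/4]$ contributes at least $c(ak)^{s-1}$ sections. So \eqref{eq:leaf} gives $\tau a^{s-1}\leq Cw^s$, that is,
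\[
(\tau/a)^{1-s/d}\leq C.
\]
Since $s<d$, this is false for large $T$.

Hence $|k\Lambda|$ separates $M$-jets at a very general point, where
\begin{equation}\label{eq:M}
M\geq c\,(\tau/a)^{1/d}\,ak.
\end{equation}

\textit{Step 3.} In this step we construct a Wronskian.

For $u\in\bG_m$, let $Y_u=\{[v,uv]\}\cong Y$, which lies over the diagonal of $X\times X$. These subvarieties cover the preimage in $P^\times$ of the diagonal of $Y\times Y$.

The conormal bundle of $Y_u$ is filtered by $\pi^*\Omega_X$ and $\pi^*\Omega_X(-\xi)$. So vanishing to order $2M$ along $Y_u$ imposes at most
\[
\sum_{i+i'<2M}h^0\bigl(X,S^i\Omega_X\otimes S^{i'}\Omega_X\otimes S^{\tau k-i'}\Omega_X(2k)\bigr)\leq CM^{2n}(ak)^{2n-1}
\]
conditions on $H^0(k\Lambda)$. Here negative symmetric powers are zero, and we used Lemma \ref{lem:upper}. By \eqref{eq:M}, for large $T$ this is at most $N/2$, where $N=\binom{M+d}{d}$.

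Since $K_P=-2n\xi$, Lemma \ref{lem:Wr} gives a non-zero section of $j\xi+Nk\,H\boxtimes H$, with $j\leq N\tau k$, of multiplicity at least $NM/2$ along $\bigcup_uY_u$.

\textit{Step 4.} We derive the contradiction.

The set $\bigcup_uY_u$ is $\bG_m$-invariant, so each weight component of this section has multiplicity at least $NM/2$ along it. By \eqref{eq:weights}, a non-zero component is a section on $Y\times Y$ with this multiplicity along the diagonal. Restrict it to $Y\times\{y\}$ for very general $y$. We obtain a non-zero element of $R_{b,Nk}$, for some $0\leq b\leq N\tau k$, of multiplicity at least $NM/2$ at $y$.

The difference
\[
2Nk\Lambda_Y-(b\xi+NkH)=(2N\tau k-b)\xi+NkH
\]
has an effective multiple, by $T$-largeness. Therefore $NM/2\leq2Nk\,\varepsilon_1(\Lambda_Y)$. Now \eqref{eq:Y} gives $M\leq Cak$, which contradicts \eqref{eq:M} for large $T$.
\end{proof}

\subsection{Boundedness of positivity of extensions}
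The argument for Theorem \ref{C} is parallel, with $\bG_a$ in place of $\bG_m$.

\begin{proof}[\textbf{Proof of Theorem \ref{C}}]
Assume that $E$ is $T$-large, and put $\tau=\lceil T\lambda\rceil$. On a big open set $U\subset X$, the extension defines a non-trivial $\bG_a$-torsor $Q_U\to U$. Sections of $S^jE(m)$ are the sections of $mH$ on $Q_U$ which have degree at most $j$ in the local fiber coordinate $u$.

Let $Q=(Q_U\times Q_U)/\bG_a$. This is a $\bG_a$-torsor over $U\times U$, with local fiber coordinate $u_1-u_2$, and it is canonically trivial over the diagonal. Let $\cE$ be the corresponding extension, let $P\supset Q$ be the compactification in Lemma \ref{lem:deg}, and put $\Lambda=\tau\xi+H\boxtimes H$. Here $d=2n+1$.

\textit{Step 1.} We construct sections of $k\Lambda$ for large and divisible $k$.

By $T$-largeness, some section $f$ of $S^{\tau k/2}E(k/2)$ has degree $p\geq\tau k/8$ in $u$. Indeed, the sections of any one degree, modulo those of lower degree, embed in $H^0(X,(k/2)H)$. The expression
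\[
\sum_{i=0}^p(-1)^i\,(\partial_u^if)(x_1,u_1)\,(\partial_u^{p-i}f)(x_2,u_2)
\]
is killed by $\partial_{u_1}+\partial_{u_2}$, so it descends to $Q$. It has degree exactly $p$ in $u_1-u_2$, and its derivatives have all smaller degrees.

Multiply these $p+1$ sections by sections of $(k/2)(H\boxtimes H)$, and apply Corollary \ref{cor:X}. We find that, if $F$ has dimension $s$ and is the preimage of a subvariety through a very general point of $X\times X$, then
\begin{equation}\label{eq:Ga}
\dim\operatorname{Im}\bigl(H^0(P,k\Lambda)\to H^0(F,k\Lambda|_F)\bigr)\geq c\,\tau k\,(\lambda k)^{s-1}.
\end{equation}
This includes the case $F=P$. Filtering by degree gives the matching upper bound, so $w=\vol(\Lambda)^{1/d}$ satisfies
\[
c\,\tau\lambda^{d-1}\leq w^d\leq C\tau\lambda^{d-1}.
\]

\textit{Step 2.} We exclude alternative (2) of Proposition \ref{prop:round}.

If $\cF$ contains the vertical direction, then \eqref{eq:leaf} and \eqref{eq:Ga} give $(\tau/\lambda)^{1-s/d}\leq C$. This is false for large $T$.

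Otherwise we use that $\cF$ is $\bG_a$-invariant. It descends to a subsheaf of degree zero in the Atiyah bundle $T_Q/\bG_a$, and this subsheaf injects into $T_{U\times U}$. By stability, it maps isomorphically in codimension one onto one or both summands of $T_{X\times X}$. Restricting to a general copy of the corresponding factor, we get an integrable connection on $Q_U$ over a big open subset of $X$.

That open set is simply connected, so the torsor has a holomorphic section over it. By Hartogs' theorem for reflexive sheaves and GAGA, this section comes from an algebraic section of $E$. It splits the extension, a contradiction.

Hence $|k\Lambda|$ separates $M$-jets at a very general point, with $M\geq c\,T^{1/d}\lambda k$.

\textit{Step 3.} We apply Lemma \ref{lem:Wr} on $Q$.

Over the diagonal, $Q$ is covered by the constant sections $Y_u\cong U$. Their conormal bundles are filtered by $\Omega_U$ and $\cO_U$. By Lemma \ref{lem:upper}, vanishing to order $2M$ along $Y_u$ imposes at most $CM^{n+1}(\lambda k)^n$ conditions. For large $T$ this is at most $N/2$, where $N=\binom{M+d}{d}$.

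Since $\omega_Q$ is trivial, we get a non-zero section of $Nk\,H\boxtimes H$ on $Q$ of multiplicity at least $NM/2$ over the diagonal. Its leading coefficient in the fiber coordinate extends to a non-zero section on $X\times X$, again of multiplicity at least $NM/2$ along the diagonal. Restricting to $X\times\{y\}$ for very general $y$, we obtain
\[
NM/2\leq Nk\,\varepsilon_1(H)\leq CNk\lambda
\]
by Corollary \ref{cor:X}. This is a contradiction for large $T$.
\end{proof}

\subsection{Boundedness of Calabi--Yau manifolds}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Choose $T$ by Theorem \ref{B}, and then $\eta$ by Theorem \ref{A}(1). Since $\Omega_X$ is not $T$-large, $\delta(\Omega_X)>\eta$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:bdd}}]
Let $D$ be a big Cartier divisor on $X$. By \cite{BCHM}, a $D$-MMP ends with a klt Calabi--Yau variety on which $D$ becomes a nef and big Weil divisor of the same volume. By \cite[Corollary 1.4]{Bi1}, its $m$-th multiple defines a birational map, for some $m$ depending only on $n$. Hence $\vol(D)\geq m^{-n}$, and the Khovanskii--Teissier inequality gives
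\[
D\cdot H^{n-1}\geq\vol(D)^{1/n}(H^n)^{(n-1)/n}\geq\tfrac1m\,(H^n)^{(n-1)/n}.
\]
So Theorem \ref{thm:main} applies with $\iota=1/m$. In Picard number one we may simply take $\iota=1$. Thus $H^n\leq(v/\eta)^{n/(n-2)}$, and boundedness follows from Theorem \ref{thm:KM}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:sub}}]
The inequality is homogeneous in $H$, so we may assume that $H$ generates $\operatorname{Pic}X$ and take $\iota=1$. Since $Z\cdot H^{n-2}\geq1$, we may also assume that $\lambda\geq\lambda_0$.

The hypothesis gives $H^{n-1}(I_Z)\neq0$. By Serre duality there is a non-split extension
\[
0\to\cO_X\to E_0\to I_Z\to0.
\]
It remains non-split on $X\setminus Z$, because a retraction $E_0\to\cO_X$ would extend across $Z$. The sheaf $E=E_0^{**}$ is reflexive and semistable, of rank two and with trivial determinant. It satisfies $c_2(E)\cdot H^{n-2}\leq Z\cdot H^{n-2}$. Theorems \ref{C} and \ref{A}(2) now give $\delta(E)>\eta$ for some $\eta$ depending only on $n$, which is the required inequality.

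If $n=3$, then $H^1(\cO_X)=0$, and an integral curve $Z$ has $H^1(\cO_Z)=0$ only if it is smooth and rational. This gives the last assertion.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:three}}]
By Theorems \ref{thm:main} and \ref{thm:sub}, each of (2) and (3) bounds $H^3$. So each implies (1), by Theorem \ref{thm:KM}. Conversely, in a bounded set there are very ample divisors with only finitely many Hilbert polynomials. This gives (2), and their general curve sections give (3).
\end{proof}

\end{document}
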